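\documentclass[11pt,letterpaper]{article}
\usepackage{fullpage,amsmath,amsthm,amssymb,enumitem}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\E}{\mathbb{E}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\bx}{\mathbf{x}}
\newcommand{\negl}{\mathrm{negl}}
\newcommand{\coll}{\mathrm{coll}}
\renewcommand{\emptyset}{\varnothing}

\begin{document}

\title{How Far Are Gross Substitutes from Submodular Valuations?\\ The Exponent Is One Third}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Dobzinski, Feige, Feldman and Paes Leme asked for the best ratio within which gross substitutes (GS) valuations on $m$ items approximate submodular valuations point-wise. They placed it between $\Omega(\frac{\log m}{\log\log m})$ and $\tilde O(\sqrt m)$. We show that it is $m^{1/3+o(1)}$.

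Our main result is a submodular valuation that cannot be approximated within a ratio of $m^{1/3-\epsilon}$ by a GS valuation, nor even by a sum of arbitrarily many GS valuations. It therefore also determines the exponent for matroid rank sums, a question raised by Devanur, Dughmi, Schwartz, Sharma and Singh. The proof uses market-clearing prices to establish a linear inequality for all GS valuations, and violates this inequality with tensor products of random subspaces. A short argument with partition matroids shows that the exponent cannot be improved.
\end{abstract}

\section{Introduction}

Let $M$ be a set of $m$ items. A \emph{valuation} is a monotone function $f:2^M\to\mathbb R$ with $f(\emptyset)=0$. Lehmann, Lehmann and Nisan~\cite{LLN} arranged the complement-free valuations in the hierarchy
\[
OXS\subsetneq GS\subsetneq Submodular\subsetneq XOS\subsetneq Subadditive .
\]
The step from gross substitutes (GS) to submodular valuations is a significant one. With GS bidders, Walrasian equilibria exist and welfare can be maximized efficiently. With submodular bidders, both guarantees are lost. The following notion measures the size of this step.

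\begin{definition}
We say that $g$ \emph{approximates} $f$ within a ratio $\alpha$ if $g\le f\le\alpha g$ on all sets. A class of valuations approximates Submodular within a ratio $\alpha$ if each submodular valuation is so approximated by some member of the class.
\end{definition}

Dobzinski, Feige, Feldman and Paes Leme~\cite{DFFP} proved that the best ratio for GS is at least $\Omega(\frac{\log m}{\log\log m})$. Building on~\cite{BDF,GHIM}, they also showed that it is at most $\tilde O(\sqrt m)$. They named the true ratio as their main open question. They asked the same question for \emph{matroid rank sums} (MRS), a class that is central to truthful mechanism design~\cite{DRY}. The MRS question goes back to Devanur et al.~\cite{DDSSS}, and both papers give only constant lower bounds for it. We determine the exponent in both questions.

\begin{theorem}[Main Result]\label{thm:main}
For every $\epsilon>0$ and every sufficiently large $m$, there is a submodular valuation on $m$ items that no sum of GS valuations approximates within a ratio of $m^{1/3-\epsilon}$. In particular, no GS valuation and no MRS valuation does so.
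\end{theorem}

The theorem is the contribution of this paper. To certify that its exponent is the right one, we include a short proof of a matching upper bound.

\begin{theorem}\label{thm:upper}
Each of the classes OXS and MRS approximates Submodular within a ratio of $O(m^{1/3}\log^3m)$.
\end{theorem}

Hence the best ratio is $m^{1/3+o(1)}$ for every class that contains OXS or MRS and consists of sums of GS valuations. In the worst case, all of GS together with addition does no better than weighted bipartite matching, up to a factor of $m^{o(1)}$.

The exponent $1/3$ also appears in the lower bound of Balcan and Harvey~\cite{BH} for learning, and in its consequences for sketches and for coverage functions~\cite{BDF,DDSSS}. Those bounds rest on counting, and their hard functions are matroid rank functions. They therefore say nothing about approximation by GS or by MRS.

The proof of Theorem~\ref{thm:main} exploits the fact that small marginal values do not accumulate under a GS valuation. Suppose that $Z$ is demanded among the items of a set $L$, and that given a set $S$, the marginal value of each item of $Z$ is at most its price. Then the same holds for every item of $L$ (Lemma~\ref{lem:dominate}). This rule can be applied any number of times with no loss.

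We construct a large set of \emph{points} and a distribution over sets of $T$ points, called \emph{boxes}. For any given valuation there are prices at which each point is demanded in only a small fraction of the boxes that contain it (Lemma~\ref{lem:prices}). We also construct long sequences of points, called \emph{sweeps}. In a sweep, each point is the last point of several boxes, and these boxes behave as if they were independent. With high probability one of them does not demand the point, so the rule carries us through the whole sweep. A GS valuation that is small on boxes and on the start of a sweep is therefore small on its later parts as well.

Most of the work lies in arranging all this while a submodular function is polylogarithmic on boxes and grows to about $T$ along sweeps. Our function is the dimension of a sum of subspaces. Finally, we hash the points into about $T^3$ items without destroying the function. This gives a gap of about $T$.

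\paragraph{Sources of the techniques.}
Deriving one layer of a sweep from the preceding layers is modeled on reconstruction arguments for extractors~\cite{TZS,SU}. Lemma~\ref{lem:hidden} is the standard expansion of inclusion graphs of subspaces, familiar from work on Grassmann graphs such as~\cite{KMS}. The hashing step generalizes the construction of Balcan and Harvey~\cite{BH}, using a predimension in the style of Hrushovski~\cite{Hr} and fingerprints in the style of Kleitman and Winston~\cite{KW}. The prices come from the usual duality for the configuration LP~\cite{BM}. Combining scales by convolution in Theorem~\ref{thm:upper} follows~\cite{DFFP}.

\paragraph{Open Questions.}
Our bounds differ by a factor of $m^{o(1)}$, and we do not know whether this can be reduced to a polylogarithmic factor. The hard valuation is obtained by the probabilistic method, and an explicit one would be of interest. We also do not determine the exact exponent when the valuation to be approximated is a coverage function.

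\section{Preliminaries}

We write $S+e$ and $S-e$ for adding and removing an item, and $f(e\mid S)=f(S+e)-f(S)$. For a price vector $p$, let $p(S)=\sum_{e\in S}p_e$. A set $Z\subseteq L$ is \emph{demanded in $L$} if it maximizes $f(Z)-p(Z)$ among the subsets of $L$. A valuation $f$ is
\begin{itemize}[noitemsep]
\item \emph{submodular} if $f(S\cup S')+f(S\cap S')\le f(S)+f(S')$ for all $S,S'$;
\item \emph{GS} if, whenever $S$ is demanded in $M$ and some prices rise, the items of $S$ whose prices did not change are contained in a set that is demanded at the new prices~\cite{KC};
\item \emph{OXS} if, for some weighted bipartite graph with $M$ as one side, $f(S)$ is the maximum weight of a matching that uses only items of $S$;
\item \emph{MRS} if it is a nonnegative combination of matroid rank functions.
\end{itemize}
OXS valuations and nonnegative multiples of matroid rank functions are GS, and GS valuations are submodular. The \emph{convolution} of $f_1,\dots,f_j$ assigns to $S$ the maximum of $\sum_i f_i(S_i)$ over partitions of $S$. A convolution of OXS valuations is OXS, as one sees by placing their graphs side by side.

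\paragraph{GS characterization.} We use two known facts.

\begin{lemma}[Exchange property~\cite{FY}]\label{lem:exchange}
Let $g$ be GS and let $y\in X\setminus Y$. Then $g(X)+g(Y)\le g(X-y)+g(Y+y)$, or there is $e\in Y\setminus X$ with $g(X)+g(Y)\le g(X-y+e)+g(Y+y-e)$.
\end{lemma}

\begin{lemma}[Splitting~{\cite[Appendix C]{DFFP}}]\label{lem:split}
Adding a duplicate of an item (a perfect substitute for it) preserves GS. So do deleting an item and adding an item of no value. Hence, if $g$ is GS on $M$, $\Omega_0\subseteq\Omega$ and $\pi:\Omega_0\to M$, then $X\mapsto g(\pi(X\cap\Omega_0))$ is GS on $\Omega$.
\end{lemma}

\paragraph{Cut distance.} The \emph{cut distance} between two random pairs $(X,Y)$ and $(X',Y')$ is the maximum of
\[
\bigl|\E[F(X)G(Y)]-\E[F(X')G(Y')]\bigr|
\]
over functions $F,G$ with values in $[0,1]$. It satisfies the triangle inequality, is at most the total variation distance, and is convex under mixtures. It does not grow when a function is applied to each side, even if the two functions use shared randomness that is independent of the pair. It is subadditive under independent products, as one sees by replacing one factor at a time with the others held fixed.

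\section{Lower Bounds via Prices and Random Subspaces}

Apart from Lemma~\ref{lem:split}, the following lemma is the only place where GS differs from submodularity in our proof.

\begin{lemma}\label{lem:dominate}
Let $g$ be GS, let $p\ge0$, and let $Z$ be demanded in $L$. If a set $S$ satisfies $g(e\mid S)\le p_e$ for all $e\in Z$, then $g(y\mid S)\le p_y$ for all $y\in L$.
\end{lemma}

\begin{proof}
We may assume that $y\notin S\cup Z$. Apply Lemma~\ref{lem:exchange} with $X=S+y$ and $Y=Z$. In the first case, $g(y\mid S)\le g(y\mid Z)\le p_y$, since $Z$ is demanded. In the second case, for some $e\in Z$,
\[
g(y\mid S)\le g(e\mid S)+g(Z+y-e)-g(Z)\le p_e+(p_y-p_e)=p_y. \qedhere
\]
\end{proof}

\begin{lemma}\label{lem:prices}
Let $g$ be a valuation on a finite set $\Omega$, let $L$ be a random subset of $\Omega$, and let $\eta>0$. There are prices $p\ge0$, and for each $A\subseteq\Omega$ a random set $Z(A)$ that is demanded in $A$, such that
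\[
\Pr[y\in Z(L)]\le\eta\Pr[y\in L]\ \text{ for all }y,\qquad\text{and}\qquad \E\,p(L)\le \E\,g(L)/\eta .
\]
\end{lemma}

\begin{proof}
Consider the linear program that chooses a distribution $Z(A)$ over the subsets of each $A$ in the support of $L$, and maximizes $\E\,g(Z(L))$ subject to the first displayed condition. Its value is at most $\E\,g(L)$. Its dual minimizes
\[
\eta\,\E\,p(L)+\E\max_{Z\subseteq L}\bigl(g(Z)-p(Z)\bigr)
\]
over $p\ge0$. Take optimal solutions of both. By complementary slackness, $Z(A)$ is always demanded in $A$. The second term of the dual is nonnegative, so $\eta\,\E\,p(L)\le\E\,g(L)$. For $A$ outside the support of $L$, choose any demanded set.
\end{proof}

\paragraph{Parameters.} Fix an integer $s\ge8$, and set
\[
q=(200s)^s,\qquad Q=1+s(q-1),\qquad d=20Qs .
\]
These are constants, and asymptotic notation may depend on them. Let $n$ be sufficiently large and let $T=q^n$, so that $n=\Theta(\log T)$. We write $\negl$ for a \emph{negligible} quantity, meaning one of size $T^{-\omega(1)}$. Let $\F$ be the field with $2^{n^2}$ elements. Choose distinct primes $N_1,\dots,N_d\in[T^{1/d},2T^{1/d}]$ and let $R=N_1\cdots N_d$. Thus $T\le R\le 2^dT$.

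\subsection{Clouds of Subspaces}

Our basic object is a tuple of $Q$ random subspaces that lie close to one another. We need them to be nearly independent given any one of them, and we need a small shift of one of them to be hard to detect.

Fix $N\in\{N_1,\dots,N_d\}$. Let $\Lambda=\F[z]/(z^N-1)$ and $\cE=\Lambda^J$, where $J=N^{7Q}$. Spans and dimensions are over $\F$. We call the elements of $[Q]$ \emph{positions}.

\begin{definition}
A \emph{type} $\mu$ assigns a nonnegative integer $\mu_A(\sigma)$ to each nonempty $A\subseteq[Q]$ and each pattern $\sigma\in\Z_N^A$. This integer must not change when a constant is added to all entries of $\sigma$.

To \emph{realize} $\mu$, create $\mu_A(\sigma)$ \emph{atoms} for each $A$ and each class of patterns $\sigma$ modulo constants. Each such atom $\omega$ has support $A_\omega=A$, a pattern $\sigma_\omega$ from that class, and an independent uniform vector $u_\omega\in\cE$. For $x\in[Q]$ let
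\[
W_x=\operatorname{span}\{z^{\sigma_\omega(x)}u_\omega : x\in A_\omega\}.
\]
\end{definition}

Multiplication by $z$ preserves the uniform distribution on $\cE$. Hence the choice of $\sigma_\omega$ within its class does not affect the law of $(W_x)_x$.

The \emph{counts} of a type are
\[
I_A(\sigma)=\sum_{A'\supseteq A}\ \sum_{\sigma'\in\Z_N^{A'}:\ \sigma'|_A=\sigma}\mu_{A'}(\sigma').
\]
This is the number of atoms whose support contains $A$ and whose pattern on $A$ is $\sigma$ up to a constant. Let $A\subseteq\beta\subseteq[Q]$. By inclusion--exclusion, the number of those atoms whose support meets $\beta$ in exactly $A$ is
\begin{equation}\label{eq:ie}
\sum_{A\subseteq A'\subseteq\beta}(-1)^{|A'\setminus A|}\sum_{\sigma'\in\Z_N^{A'}:\ \sigma'|_A=\sigma}I_{A'}(\sigma').
\end{equation}
Consequently, \emph{the law of $(W_x)_{x\in\beta}$ depends only on the counts $I_A$ with $A\subseteq\beta$}. Conversely, take any integer functions $I_A$ that are invariant under adding constants. If \eqref{eq:ie} with $\beta=[Q]$ is always nonnegative, then it defines a type whose counts are the $I_A$.

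We start from a smooth type. Let $w=n^{Q+5}$. For $j\in\Z_N$, let $\|j\|$ be the distance from $j$ to $0$, and put
\[
\nu(j)=\left\lceil \frac{N^4}{(w+\|j\|)^3}\right\rceil,\qquad \bar\nu=\sum_j\nu(j)\le N^5 .
\]
Then $\nu(j\pm1)/\nu(j)=1\pm O(1/w)$, and the mean of $\|j\|$ under $\nu/\bar\nu$ is $O(w)$. Define
\[
\mu^0_A(\sigma)=n^{|A|}\,\bar\nu^{\,Q-|A|}\sum_{c\in\Z_N}\prod_{x\in A}\nu(\sigma(x)-c).
\]
Summing over extensions of $\sigma$ shows that its counts are $I^0_A=(n+1)^{Q-|A|}\mu^0_A$. In particular, each position lies in the supports of exactly
\[
D=n(n+1)^{Q-1}\bar\nu^{\,Q}\le N^{6Q}
\]
atoms.

Next we perturb the counts. For each $A$ with $|A|\ge2$, choose a vector $\theta^A\in\Z^A$. All entries of all these vectors are independent, and each takes the value $j\in[-n^3,n^3]$ with probability proportional to $(1-1/n)^{|j|}$. Set
\[
I^\theta_A(\sigma)=I^0_A(\sigma-\theta^A)\ \text{ for }|A|\ge2,\qquad I^\theta_{\{x\}}=D .
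\]
The \emph{spread} of an atom is the least $r$ such that all entries of its pattern are within distance $r$ of a single element of $\Z_N$.

\begin{lemma}\label{lem:type}
For every outcome $\theta$, the $I^\theta_A$ are the counts of a type $\mu^\theta$, all of whose values are positive. This type has at most $(1+2/n)D$ atoms, and their spreads sum to $O(wD)$.
\end{lemma}

\begin{proof}
Pointwise, $I^\theta_A=(1\pm O(1/w))^{Qn^3}I^0_A=(1\pm O(n^{-Q-2}))I^0_A$. For the type $\mu^0$, each inner sum in \eqref{eq:ie} is at most $I^0_A(\sigma)$. So the perturbation changes \eqref{eq:ie} by at most $O(n^{-Q-2})I^0_A(\sigma)=O(n^{-2})\mu^0_A(\sigma)$. That is, $\mu^\theta=(1\pm O(n^{-2}))\mu^0$.

The type $\mu^0$ has $n^{|A|}\bar\nu^Q$ atoms with support $A$, and so at most $(1+1/n)D$ atoms in all. Up to a constant, the pattern of a random atom with support $A$ has independent entries with law $\nu/\bar\nu$. Its expected spread is therefore $O(w)$. Both bounds transfer to $\mu^\theta$.
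\end{proof}

We now use all $d$ primes, and write $\Lambda_l,\cE_l,D_l$ for the objects that belong to $N_l$. A \emph{label} is a tuple $\ell=(W^1,\dots,W^d)$ of subspaces $W^l\subseteq\cE_l$ with $\dim W^l\le D_l$. Its shift is $z\ell=(zW^1,\dots,zW^d)$, so $z^R\ell=\ell$. The label is \emph{free} if each $W^l$ is spanned by $D_l$ vectors that are linearly independent over $\Lambda_l$. The binary logarithm of the number of labels is at most
\begin{equation}\label{eq:labels}
\sum_l n^2D_lN_l^{7Q+1}\le dn^2(2T^{1/d})^{14Q}\le T^{1/s}.
\end{equation}

\begin{definition}
A \emph{cloud} is the random tuple of labels $(\ell_x)_{x\in[Q]}$ obtained as follows. Independently for each $l\in[d]$, choose $\theta$ and realize $\mu^\theta$ in $\cE_l$. The resulting $W_x$ is the $l$th entry of $\ell_x$.
\end{definition}

The large field enters through the next lemma. It says that one unknown vector hides all the others in a span.

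\begin{lemma}\label{lem:hidden}
Let $u_0,u_1,\dots,u_j$ be independent uniform vectors in a finite vector space over $\F$. The pair $(\operatorname{span}(u_0,\dots,u_j),\,(u_1,\dots,u_j))$ is within cut distance $|\F|^{-1/2}$ of an independent pair with the same marginals.
\end{lemma}

\begin{proof}
Write $u=(u_1,\dots,u_j)$, and let $F(u_0,u)\in[0,1]$ depend only on the span. Fix a nontrivial additive character $\chi$ of $\F$ and expand
\[
F(u_0,u)=\sum_\xi\hat F(u_0,\xi)\,\chi\Bigl(\sum_i\xi_i(u_i)\Bigr),
\]
where $\xi$ ranges over $j$-tuples of linear functionals. The function $F$ is unchanged when a multiple of $u_0$ is added to any $u_i$. So $\hat F(u_0,\xi)=0$ unless $\xi_i(u_0)=0$ for all $i$. For $\xi\ne0$, this event has probability at most $1/|\F|$. By Cauchy--Schwarz and Parseval,
\[
\operatorname{Var}_u\bigl(\E_{u_0}F\bigr)=\sum_{\xi\ne0}\bigl|\E_{u_0}\hat F(u_0,\xi)\bigr|^2\le\frac1{|\F|}\,\E F^2\le\frac1{|\F|}.
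\]
The covariance of $F$ with any $G(u)\in[0,1]$ is thus at most $|\F|^{-1/2}$ in absolute value.
\end{proof}

\begin{lemma}\label{lem:cloud}
Let $(\ell_x)_x$ be a cloud, and let $x\in\beta\subseteq[Q]$.
\begin{enumerate}[label=(\alph*)]
\item The law of the cloud is invariant under permuting the positions, and under shifting all labels by $z$. Each label is free with probability $1-\negl$.
\item For every value of $\ell_x$ and every function $F$ with values in $[0,1]$,
\[
\E\bigl[F((z^{-1}\ell_{x'})_{x'\in\beta-x})\mid\ell_x\bigr]\le(1+O(1/n))\,\E\bigl[F((\ell_{x'})_{x'\in\beta-x})\mid\ell_x\bigr]+\negl .
\]
\item Let $\gamma=([Q]\setminus\beta)+x$. The pair $((\ell_{x'})_{x'\in\beta},(\ell_{x'})_{x'\in\gamma})$ is within negligible cut distance of the pair obtained by drawing $\ell_x$ and then drawing the two sides independently given $\ell_x$.
\end{enumerate}
\end{lemma}

\begin{proof}
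Since the $d$ realizations are independent, it suffices to treat one of them. Whatever $\theta$ is, $W_x$ is the span of $D$ independent uniform vectors. So $W_x$ is independent of $\theta$.

(a) The invariances are immediate from the construction. A fixed nonzero $\Lambda$-combination of $D$ uniform vectors vanishes with probability at most $|\F|^{-J}$. There are at most $|\F|^{ND}$ combinations, and $ND<J$.

(b) Shifting the positions of $\beta-x$ by $z^{-1}$ subtracts $1$ from their entries in all patterns. On $\beta$, and up to a constant, this is the same as adding $1$ to the entry at $x$. The counts $I_A$ with $A\subseteq\beta$ therefore change exactly as if each $\theta^A(x)$ with $x\in A\subseteq\beta$ had been increased by $1$.

There are $O(1)$ such entries. The probability that one of them leaves the range $[-n^3,n^3]$ is $O((1-1/n)^{n^3})$, which is negligible. Within the range, the increase multiplies the probability of each value of $\theta$ by at most $(1-1/n)^{-O(1)}$. As $W_x$ is independent of $\theta$, the same comparison holds given $W_x$.

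(c) Fix $\theta$, and give each atom whose support contains $x$ a pattern with $\sigma_\omega(x)=0$. Condition on $W_x=W$. Except with negligible probability, $\dim W=D$, and the vectors of these $D$ atoms form a uniform basis of $W$. Replace them by independent uniform vectors of $W$, keeping $W_x=W$. This costs $O(1/|\F|)$ in total variation.

Group the atoms whose supports meet $\beta$ according to $A_\omega\cap\beta$ and to the class of their pattern on that set. Within a group, choose patterns that agree on $\beta$. The vectors of a group are then independent and uniform, either all in $W$ or all in $\cE$. The $\beta$ side is a function of the spans of the groups.

All values of $\mu^\theta$ are positive, so each group has an atom whose support is contained in $\beta$. Given $W$, the $\gamma$ side does not depend on the vector of this atom. Apply Lemma~\ref{lem:hidden} to each of the at most $2D$ groups, with this vector as $u_0$. It follows that, given $\theta$ and $W$, the two sides are within negligible cut distance of an independent pair.

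Given $W$, the law of the $\beta$ side depends only on the $\theta^A$ with $A\subseteq\beta$. The law of the $\gamma$ side depends only on the $\theta^A$ with $A\subseteq\gamma$. These are disjoint families of variables, because $|\beta\cap\gamma|=1$. Averaging over $\theta$ completes the proof.
\end{proof}

\subsection{Points, Sweeps and Boxes}

A point will consist of $n$ labels. To keep a few labels from forming too many points, we use a sparse random graph. Let
\[
k=Qn,\qquad h=\lceil T^{1/s}\rceil,\qquad \rho=2^{-h},
\]
and fix a set of $\rho^{-10k}$ \emph{tags}. A \emph{class} is a pair consisting of a coordinate $i\in[n]$ and an orbit of labels under $z$. A \emph{vertex} is a class together with a tag. By \eqref{eq:labels}, there are at most $\rho^{-11k}$ vertices.

\begin{lemma}\label{lem:graph}
There is a simple graph $H$ on the vertices with the following properties.
\begin{enumerate}[label=(\roman*)]
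\item For every set $A$ of at most $2k$ vertices, every class contains $(1\pm\rho)\rho^{|A|-10k}$ vertices that are adjacent to all of $A$.
\item Every set of at most $\rho^{-1/4}$ vertices can be ordered so that each vertex has at most $60k$ later neighbors in the set.
\end{enumerate}
\end{lemma}

The proof is in Appendix~\ref{app:graph}. We fix such a graph. Placing one vertex at a time, (i) gives the following count. If $|A|+j\le2k$, then the number of ways to choose a $j$-clique from $j$ prescribed classes, with all its vertices adjacent to all of $A$, is
\begin{equation}\label{eq:count}
(1\pm\negl)\,\rho^{\,j|A|+\binom j2-10kj}.
\end{equation}
In particular, a fixed part of a uniformly random clique of size at most $k$ on prescribed classes is itself uniform, up to a factor of $1\pm\negl$.

A tagged label placed in coordinate $i$ determines a vertex, and shifting the label does not change the vertex.

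\begin{definition}
A \emph{point} is a tuple of $n$ tagged labels, one in each coordinate, whose vertices form a clique in $H$. Two tuples represent the same point if one is obtained from the other by shifts $z^{t_1},\dots,z^{t_n}$ with $t_1+\dots+t_n=0$. The set of points is $\Omega$.

The point $z^ty$ is obtained by shifting any one label of $y$ by $z^t$. The \emph{fiber} of $y$ is $\{z^ty:t\in\Z\}$. It consists of all points that have the same vertices as $y$.
\end{definition}

\begin{definition}
To draw a \emph{sweep}, draw $n$ independent clouds $(\ell_{i,x})_{x\in[Q]}$, one for each coordinate $i$. Tag their $k$ labels uniformly at random, subject to the $k$ vertices forming a clique. For $\bx\in[Q]^n$ and $t\in\Z$, let $y(\bx,t)$ be $z^t$ times the point $(\ell_{1,x_1},\dots,\ell_{n,x_n})$ with these tags. Let
\[
S=\{y(\bx,t):\bx\in[Q]^n,\ -n<t\le0\},\qquad B=\{y(\mathbf 1,t):1\le t\le R\}.
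\]

To draw a \emph{box}, draw $n$ independent clouds and keep only the positions in $[q]$. Tag the $qn$ remaining labels uniformly at random, subject to their vertices forming a clique. The box is $L=\{y(\bx,0):\bx\in[q]^n\}$, and its \emph{root} is $y(\mathbf 1,0)$.
\end{definition}

A box has exactly $T$ points. By Lemma~\ref{lem:cloud}(a), its root is a uniform element of it.

Fix $\bx\in[Q]^n$. For each $i$, split $[Q]-x_i$ into $s$ sets of size $q-1$, and add $x_i$ to each of them. Call the resulting sets $\beta_i^1,\dots,\beta_i^s$. In a sweep, define
\[
L_j(\bx,t)=\bigl\{y(\bx',\,t-\operatorname{dist}(\bx,\bx')):\bx'\in\beta^j_1\times\dots\times\beta^j_n\bigr\},
\]
where $\operatorname{dist}$ is the Hamming distance. This set contains $y(\bx,t)$, and all its other points have times in $[t-n,t-1]$. The next lemma says that these $s$ sets act like independent boxes with root $y(\bx,t)$.

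\begin{lemma}\label{lem:sampler}
Let $\eta=T^{-5/s}$. Let $F(A,y)\in[0,1]$ be defined for all $A\subseteq\Omega$ and $y\in A$. Suppose that a random box $L$ with root $y$ satisfies $\E[F(L,y)\mid y]\le\eta$ for every possible value of $y$. Then for every $\bx$ and $t$, a random sweep satisfies
\[
\E\prod_{j=1}^sF\bigl(L_j(\bx,t),\,y(\bx,t)\bigr)=O(T^{-5}).
\]
\end{lemma}

\begin{proof}
Shifting the first cloud preserves the law of the sweep, so we may take $t=0$. Fix $j$. Let $O$ be the tuple of tagged labels at the positions $x_i$. Let $X$ consist of the tagged labels at the positions $\beta_i^j$, and let $Y$ consist of those at the positions $([Q]\setminus\beta_i^j)+x_i$, for all $i$. The $j$th factor $F_j$ of the product is a function of $X$. All other factors are functions of $Y$.

Define a pair $(X',Y')$ as follows. Draw the labels of $O$, and tag them by a uniform clique. Then, independently for the two sides, draw the remaining labels given the labels of $O$, and tag them by a uniform extension of the clique.

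\smallskip\noindent\emph{Step 1: $(X,Y)$ and $(X',Y')$ are within negligible cut distance.}
Keep the labels as in the sweep, and tag them as in $(X',Y')$. For any fixed labels this changes the pair by a negligible cut distance. This is the usual Cauchy--Schwarz argument for quasi-random graphs, and we give it as Lemma~\ref{lem:tags} in Appendix~\ref{app:graph}. Now each tagged side is a function of its own labels and of shared independent randomness. So we may apply Lemma~\ref{lem:cloud}(c) to each of the $n$ clouds.

\smallskip\noindent\emph{Step 2: $\E[F_j(X')\mid O]=O(\eta)$ for every value of $O$.}
The set $L_j(\bx,0)$ is what one gets by shifting all labels of $X$ outside $O$ by $z^{-1}$, and then forming all $T$ tuples. Apply Lemma~\ref{lem:cloud}(b) to each cloud, noting that shifts do not affect the choice of tags. This removes the shifts, at the cost of a factor $(1+O(1/n))^n=O(1)$ and a negligible additive term.

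By \eqref{eq:count}, the unshifted $X'$ given $O$ has the law of a box given that its root tuple is $O$, up to a factor of $1\pm\negl$. Shifting the $n$ clouds of a box by amounts that sum to zero preserves its law and fixes each of its points. Hence conditioning on the root tuple has the same effect on $(L,y)$ as conditioning on the root point. The hypothesis on $F$ now gives the bound.

\smallskip
Since $X'$ and $Y'$ are independent given $O$, the two steps yield
\[
\E\prod_{j'\ge j}F_{j'}\le O(\eta)\,\E\prod_{j'>j}F_{j'}+\negl .
\]
Applying this for $j=1,\dots,s$ gives $O(\eta^s)+\negl=O(T^{-5})$.
\end{proof}

\subsection{A Linear Inequality for GS Valuations}

\begin{proposition}\label{prop:ineq}
Let $S$ and $B$ come from a random sweep, and let $L$ be a random box. Every GS valuation $g$ on $\Omega$ satisfies
\begin{equation}\label{eq:main}
\E\,g(B)\le\E\,g(S)+2^{d+1}T^{5/s}\,\E\,g(L)+\frac{g(\Omega)}R .
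\end{equation}
Consequently, so does every sum of GS valuations.
\end{proposition}

\begin{proof}
Apply Lemma~\ref{lem:prices} to the random box with $\eta=T^{-5/s}$, and let $F(A,y)=\Pr[y\in Z(A)]$. The root of a box is a uniform element of it, so
\[
\E[F(L,y)\mid y]=\frac{\Pr[y\in Z(L)]}{\Pr[y\in L]}\le\eta .
\]

Draw a sweep. For each $\bx\in[Q]^n$, $t\in[R]$ and $j\in[s]$, independently draw the demanded set $Z(L_j(\bx,t))$. Call $(\bx,t)$ \emph{stuck} if all $s$ of its demanded sets contain $y(\bx,t)$. By Lemma~\ref{lem:sampler} and the bound $Q^n\le T^2$, the probability that some pair is stuck is at most $Q^nR\cdot O(T^{-5})\le1/R$.

Suppose that no pair is stuck. We claim that
\[
g(y(\bx,t)\mid S)\le p_{y(\bx,t)}\qquad\text{for all $\bx$ and all }-n<t\le R .
\]
For $t\le0$ the point lies in $S$, and its marginal value is $0$. For $t\ge1$, choose $j$ such that $Z(L_j(\bx,t))$ omits $y(\bx,t)$. All points of this demanded set have times in $[t-n,t-1]$, so by induction they satisfy the claim. Lemma~\ref{lem:dominate} extends it to $y(\bx,t)$.

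By submodularity, the claim gives $g(B)\le g(S)+p(B)$. If some pair is stuck, we use $g(B)\le g(\Omega)$ instead.

By Lemma~\ref{lem:cloud}(a) and \eqref{eq:count}, each point $y(\mathbf 1,t)$ has the law of the root of a box, up to a factor of $1\pm\negl$. Therefore
\[
\E\,p(B)\le 2R\cdot\frac{\E\,p(L)}T\le\frac{2^{d+1}}{\eta}\,\E\,g(L).
\]
This proves \eqref{eq:main}. The inequality is linear in $g$, so it is preserved under sums.
\end{proof}

\subsection{A Submodular Function that Violates the Inequality}

Call a point \emph{free} if all its labels are free, and let $\Omega_0$ be the set of free points. A fiber is either contained in $\Omega_0$ or disjoint from it.

Let $y\in\Omega_0$ have labels $\ell_i=(W_i^1,\dots,W_i^d)$. Inside the $n$-fold tensor power of $\cE_l$ \emph{over $\Lambda_l$}, let
\[
V_y^l=\operatorname{span}\{u_1\otimes\dots\otimes u_n:u_i\in W_i^l\}.
\]
Powers of $z$ move freely between the factors, so $V^l_y$ does not depend on the tuple that represents $y$. Let $V_y=V_y^1\otimes\dots\otimes V_y^d$, where this tensor product is over $\F$. For $X\subseteq\Omega_0$ define
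\[
\phi(X)=\frac{\dim\sum_{y\in X}V_y}{\prod_lD_l^n},\qquad f_0(X)=\sum_{a}\phi(X_a).
\]
Here $a$ ranges over the vertices of $H$, and $X_a$ is the set of points of $X$ that have $a$ as a vertex. Both $\phi$ and $f_0$ are submodular valuations, and $f_0\ge\phi$. Set $K=(200Q)^n$. Then $R\le K\le T^{1+1/s}$.

\begin{lemma}\label{lem:f0}
The functions $\phi$ and $f_0$ have the following properties.
\begin{enumerate}[label=(\alph*)]
\item Each free fiber has $R$ points, and $\phi(X)=|X|$ for each subset $X$ of it.
\item For every outcome of the sweep and of the box, $f_0(S\cap\Omega_0)$ and $f_0(L\cap\Omega_0)$ are at most $n^{O(1)}$.
\item For each integer $t\in[R]$ there is a family of $2^{O(n^2ht)}$ subsets of $\Omega_0$, each of size at most $4Kt$, such that every $X$ with $f_0(X)\le t$ is contained in one of them.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Tensoring with a free module preserves injectivity. Hence the tensor products of $\Lambda_l$-independent families are $\Lambda_l$-independent. So $\dim V_y^l=D_l^n$, and the $N_l$ shifts of $V_y^l$ are linearly independent subspaces. We have $V_{z^ty}=\bigotimes_lz^tV^l_y$. By the Chinese remainder theorem, these are independent subspaces for $t=1,\dots,R$.

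(b) Fix $l$ and write $D=D_l$. The space $V^l_{y(\bx,t)}$ is spanned by vectors of the form
\[
z^{\,t+\sum_i\sigma_{\omega_i}(x_i)}\,u_{\omega_1}\otimes\dots\otimes u_{\omega_n},
\]
where $\omega_i$ is an atom of the $i$th cloud whose support contains $x_i$. Fix the atoms, and let $r_i$ be the spread of $\omega_i$. As $\bx$ varies and $-n<t\le0$, the exponent takes at most $n+2\sum_ir_i$ values modulo $N_l$. By Lemma~\ref{lem:type}, summing over the atoms gives at most
\[
n\bigl((1+2/n)D\bigr)^n+2n\cdot O(wD)\bigl((1+2/n)D\bigr)^{n-1}=O(nw)\,D^n
\]
vectors. Multiplying over $l$, we get $\phi(S\cap\Omega_0)\le O(nw)^d$. The points of $S$ use only $k$ vertices, so $f_0(S\cap\Omega_0)\le k\cdot O(nw)^d=n^{O(1)}$. The same count applies to $L$.

(c) Let $f_0(X)\le t$. For each vertex $a$, build $P_a\subseteq X_a$ by repeatedly adding a point whose marginal value under $\phi$ exceeds $1/2$, for as long as one exists. Then $|P_a|\le2\phi(X_a)$, so $\sum_a|P_a|\le2t$. Also, $X$ is contained in
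\[
C=\{y\in\Omega_0:\ \phi(y\mid P_a)\le1/2\text{ for every vertex $a$ of }y\}.
\]
The set $C$ is determined by at most $2t$ pairs of a point and one of its vertices. Since $\log|\Omega|=O(nkh)=O(n^2h)$, there are $2^{O(n^2ht)}$ such sets.

It remains to bound $|C|$. Single points have $\phi$-value $1$, so the points of $C$ use only vertices $a$ with $P_a\ne\emptyset$. There are at most $2t\le\rho^{-1/4}$ of these. Order them as in Lemma~\ref{lem:graph}(ii). Each of them is the first vertex of at most $\binom{60k}{n-1}\le(60eQ)^n\le K$ cliques of size $n$.

Consider one such clique, with first vertex $a$, and suppose that its fiber has $j$ points in $C$. By (a) and submodularity, $j\le\phi(P_a)+j/2$, so $j\le2|P_a|$. Hence $|C|\le\sum_a2K|P_a|\le4Kt$.
\end{proof}

Parts (a) and (b) show that $f_0$ violates \eqref{eq:main} by a factor close to $T$. However, $\Omega$ is far too large. Part (c) is what allows us to shrink it.

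\subsection{Gap of $m^{1/3-\epsilon}$ between GS and Submodular via Hashing}

\begin{lemma}\label{lem:hash}
There is $\lambda=O(n^2h)$ such that the following holds whenever $|M|=m\ge K^2R$. There are a map $\pi:\Omega_0\to M$ and a submodular valuation $f$ on $M$ with $f(M)\le R$ such that
\[
f(\pi(X))\le\lambda f_0(X)\ \text{ for all }X\subseteq\Omega_0,\qquad f(\pi(B))\ge R/2\ \text{ for all free fibers }B.
\]
\end{lemma}

\begin{proof}
Choose $\pi$ uniformly at random, and let $\coll(X)=|X|-|\pi(X)|$. This function is monotone in $X$. Let $\lambda$ be $4n^2h$ times a large integer constant.

Fix $t\in[R]$, a set $C$ from Lemma~\ref{lem:f0}(c), and a free fiber $B$. Then $|C\cup B|\le5Kt$. Expose the images of these points one at a time. Each repeats an earlier image with probability at most $5Kt/m$. So, with $j=\lambda t/4$,
\[
\Pr[\coll(C\cup B)\ge j]\le\left(\frac{e\,(5Kt)^2}{jm}\right)^{j}\le\left(\frac{100e}\lambda\right)^j\le2^{-\lambda t/4}.
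\]
A union bound over $t$, $C$ and $B$ gives a map $\pi$ for which none of these events occurs. Every nonempty $X$ has $f_0(X)\ge1$. Taking $t=\max\{1,\lceil f_0(X)\rceil\}$, we conclude that whenever $f_0(X)\le R$,
\begin{equation}\label{eq:coll}
\coll(X)\le\tfrac\lambda2f_0(X),\qquad \coll(X\cup B)\le\tfrac\lambda2f_0(X)+\tfrac\lambda4\ \text{ for all free fibers }B.
\end{equation}

For $A\subseteq M$ define
\[
\Phi(A,X)=\lambda f_0(X)-|X|+|A\cup\pi(X)|,\qquad f(A)=\min\Bigl\{R,\ \min_{X:\,f_0(X)\le R}\Phi(A,X)\Bigr\}.
\]
By \eqref{eq:coll}, $\Phi(A,X)\ge\frac\lambda2f_0(X)\ge0$ for all $X$ in the minimum. The function $f$ is monotone, and taking $X=\emptyset$ shows that $f(\emptyset)=0$.

We check submodularity for two sets $A,A'$. If $f(A)=R$, then $f(A\cup A')\le f(A)$ and $f(A\cap A')\le f(A')$, so we are done. The case $f(A')=R$ is symmetric. Otherwise, let $X,X'$ attain the two minima. Then $f_0(X),f_0(X')\le2R/\lambda$, so both $X\cup X'$ and $X\cap X'$ have $f_0$-value at most $R$. Since $f_0$ is submodular and $\pi(X\cap X')\subseteq\pi(X)\cap\pi(X')$,
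\[
\Phi(A\cup A',X\cup X')+\Phi(A\cap A',X\cap X')\le\Phi(A,X)+\Phi(A',X').
\]
Hence $f$ is submodular.

If $f_0(X)\le R$, then $f(\pi(X))\le\Phi(\pi(X),X)\le\lambda f_0(X)$. Otherwise, $f(\pi(X))\le R\le\lambda f_0(X)$.

Finally, let $B$ be a free fiber and let $f_0(X)\le R$. By Lemma~\ref{lem:f0}(a), $|B\cap X|\le f_0(X)$. Using \eqref{eq:coll},
\[
\Phi(\pi(B),X)=\lambda f_0(X)+|B\setminus X|-\coll(X\cup B)\ge R-\lambda/4\ge R/2. \qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Choose $s\ge8$ with $\frac{1-7/s}{3+2/s}>\frac13-\epsilon$. Given $m$, take the largest $n$ for which $2^dT^{3+2/s}\le m$. Then $K^2R\le m$ and $T=\Omega(m^{1/(3+2/s)})$. Let $\pi$ and $f$ be as in Lemma~\ref{lem:hash}.

Suppose that $g$ is a sum of GS valuations with $g\le f\le\alpha g$. By Lemma~\ref{lem:split}, $g'(X)=g(\pi(X\cap\Omega_0))$ is a sum of GS valuations on $\Omega$. So $g'$ satisfies \eqref{eq:main}.

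By Lemmas~\ref{lem:f0}(b) and~\ref{lem:hash}, both $g'(S)$ and $g'(L)$ are always at most $\lambda n^{O(1)}=T^{1/s+o(1)}$. Also $g'(\Omega)\le R$. The right-hand side of \eqref{eq:main} is therefore at most $T^{6/s+o(1)}$.

The fiber $B$ is free with probability at least $1/2$, and in that case $g'(B)\ge R/(2\alpha)$. The left-hand side of \eqref{eq:main} is therefore at least $T/(4\alpha)$.

It follows that $\alpha\ge T^{1-7/s}>m^{1/3-\epsilon}$ for all sufficiently large $m$.
\end{proof}

\section{Upper Bounds via Partition Matroids}

We first handle a single scale. Call a set $B$ \emph{solid} for $f$ if $f(B')\ge|B'|$ for all $B'\subseteq B$. A \emph{partition rank function} has the form $r(S)=\sum_i\min\{c_i,|S\cap A_i|\}$, with disjoint parts $A_i$ and nonnegative integer capacities $c_i$. Such a function is both OXS and a matroid rank function.

\begin{lemma}\label{lem:scale}
Let $f$ be a submodular valuation, let $b\ge1$ be an integer, and let $\alpha=m^{1/3}$. There is a partition rank function $r$ such that
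\begin{enumerate}[label=(\alph*),noitemsep]
\item $r\le9\alpha f$;
\item $r(B)\ge b/2$ for every solid set $B$ of size $b$;
\item items $e$ with $f(\{e\})\le1/2$ lie in no part.
\end{enumerate}
\end{lemma}

\begin{proof}
Call a nonempty set $A$ \emph{dense} if $f(A)\le b/\alpha$ and $|A|\ge\alpha f(A)$. We select dense sets in phases, each of which starts with $X=\emptyset$. An item $e$ is \emph{available} if it was not selected in an earlier phase and $f(e\mid X)>1/2$. As long as $f(X)\le b/4$, we select a dense set of available items and add it to $X$. When $f(X)$ exceeds $b/4$, the phase is \emph{complete} and a new one starts. The process stops when no dense set of available items exists.

The parts of $r$ are the sets selected in complete phases, each with capacity $\lfloor b/\alpha\rfloor$, and the set $A_*$ of items available at the end, with capacity $b$. Property (c) is clear.

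(a) By subadditivity, a complete phase selects at least $\alpha b/4$ items. So there are at most $4m/(\alpha b)$ complete phases. Fix a set $S$ and a phase, and take one item of $S$ from each part of the phase that $S$ meets. In the order of selection, each of these items has marginal value above $1/2$. So $S$ meets at most $2f(S)$ parts of the phase. The complete phases therefore contribute at most
\[
\frac b\alpha\cdot2f(S)\cdot\frac{4m}{\alpha b}=8\alpha f(S).
\]
The set $S\cap A_*$ is not dense, so $\min\{b,|S\cap A_*|\}\le\alpha f(S)$.

(b) For each selected set $A$ we have $|B\cap A|\le f(A)\le b/\alpha$. So $B$ exceeds no capacity. Let $B'$ be the set of items of $B$ that lie in no part. Each has marginal value at most $1/2$ given the final $X$, and $f(X)\le b/4$. Hence $|B'|\le f(B')\le b/4+|B'|/2$, which gives $|B'|\le b/2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:upper}]
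For integer powers of two $\delta>0$ and $1\le b\le m$, let $r_{\delta,b}$ be the function that Lemma~\ref{lem:scale} gives for $f/\delta$ and $b$. Put $g_{\delta,b}=\delta\,r_{\delta,b}$.

Let $f(S)>0$, and order $S$ greedily, so that the marginal values are $\delta_1\ge\delta_2\ge\cdots$. They sum to $f(S)$, so some $j$ has $j\delta_j\ge f(S)/(1+\ln m)$. Round $\delta_j$ and $j$ down to powers of two $\delta$ and $b$. The first $b$ items form a solid set for $f/\delta$, so
\[
g_{\delta,b}(S)\ge\frac{\delta b}2\ge\frac{f(S)}{8(1+\ln m)}.
\]
Keep only the finitely many pairs $(\delta,b)$ that arise in this way from some set.

Now fix $S$ and $b$. The functions with $\delta\ge2f(S)$ vanish on $S$, by (c). Those with $\delta\le f(S)/m$ contribute at most $2f(S)$ in total, since $g_{\delta,b}\le\delta m$. Each of the remaining $O(\log m)$ functions contributes at most $9m^{1/3}f(S)$, by (a). Altogether,
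\[
\frac{f}{8(1+\ln m)}\le\max_{\delta,b}g_{\delta,b}\le\sum_{\delta,b}g_{\delta,b}\le O(m^{1/3}\log^2m)\,f .
\]
The sum is MRS. The convolution of the $g_{\delta,b}$ is OXS, and it lies between the maximum and the sum. After scaling, each of the two approximates $f$ within a ratio of $O(m^{1/3}\log^3m)$.
\end{proof}

\appendix
\section*{APPENDIX}
\section{Properties of the Random Graph}\label{app:graph}

\begin{proof}[Proof of Lemma~\ref{lem:graph}]
Include each edge independently with probability $\rho$.

For (i), fix $A$ and a class. The number in question is binomial, with mean $(\rho^{-10k}-O(k))\rho^{|A|}\ge\rho^{-8k}/2$. By the Chernoff bound, it falls outside the stated range with probability $\exp(-\Omega(\rho^{2-8k}))$. There are only $\rho^{-O(k^2)}$ choices of $A$ and the class, so (i) holds with probability $1-o(1)$.

For (ii), let $t\le\rho^{-1/4}$. The probability that some $t$ vertices span at least $30kt$ edges is at most
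\[
\rho^{-11kt}(t^2\rho)^{30kt}\le\rho^{4kt}.
\]
The sum of these bounds over $t\ge1$ is $o(1)$. If no such set exists, then every nonempty set of at most $\rho^{-1/4}$ vertices has a vertex with at most $60k$ neighbors in the set. Removing such vertices one after another gives the required order.
\end{proof}

The last lemma is the standard passage from codegrees to discrepancy~\cite{CGW}, applied to cliques of $H$.

\begin{lemma}\label{lem:tags}
Let $(\mathbf o,\mathbf a,\mathbf b)$ be a uniformly random clique of $H$ on $k$ prescribed classes, divided into three prescribed parts. Then $((\mathbf o,\mathbf a),(\mathbf o,\mathbf b))$ is within negligible cut distance of the pair obtained by choosing a uniform clique $\mathbf o$, and then choosing $\mathbf a$ and $\mathbf b$ as independent uniform extensions of $\mathbf o$ to a clique.
\end{lemma}

\begin{proof}
By \eqref{eq:count}, the two laws of $\mathbf o$ agree up to a factor of $1\pm\negl$. So we fix $\mathbf o$. Below, $\mathbf a$, $\mathbf a'$ and $\mathbf b$ are independent uniform extensions, with $\mathbf a'$ distributed like $\mathbf a$.

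Let $\kappa(\mathbf a,\mathbf b)$ equal $\rho^{-|\mathbf a||\mathbf b|}$ if every vertex of $\mathbf a$ is adjacent to every vertex of $\mathbf b$, and $0$ otherwise. By \eqref{eq:count},
\[
\E_{\mathbf b}\,\kappa(\mathbf a,\mathbf b)=1\pm\negl,\qquad
\E_{\mathbf b}\,\kappa(\mathbf a,\mathbf b)\kappa(\mathbf a',\mathbf b)=(1\pm\negl)\,\rho^{-|\mathbf b|\,|\mathbf a\cap\mathbf a'|}.
\]
The true law of $(\mathbf a,\mathbf b)$ has density $\kappa/\E\kappa=(1\pm\negl)\kappa$ with respect to the independent law. For $F,G$ with values in $[0,1]$, Cauchy--Schwarz gives
\begin{align*}
\bigl|\E\,F(\mathbf a)G(\mathbf b)(\kappa(\mathbf a,\mathbf b)-1)\bigr|^2
&\le\E_{\mathbf a,\mathbf a'}\bigl|\E_{\mathbf b}(\kappa(\mathbf a,\mathbf b)-1)(\kappa(\mathbf a',\mathbf b)-1)\bigr|\\
&\le(1+\negl)\,\E\,\rho^{-|\mathbf b|\,|\mathbf a\cap\mathbf a'|}-1+\negl .
\end{align*}
Up to a factor of $1\pm\negl$, we may draw $\mathbf a'$ one vertex at a time. Each vertex is then uniform among at least $\rho^{-9k}/2$ candidates, so it lies in $\mathbf a$ with probability at most $2k\rho^{9k}$. Since $|\mathbf b|\le k$,
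\[
\E\,\rho^{-|\mathbf b|\,|\mathbf a\cap\mathbf a'|}\le(1+\negl)(1+2k\rho^{8k})^k=1+\negl .
\]
The cut distance is therefore negligible.
\end{proof}

\end{document}
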